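# Almost global existence of periodic capillarity-gravity water waves for all values of gravity and surface tension

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that small periodic solutions of the capillarity-gravity water waves equations in one space dimension exist for times $\epsilon^{-N}$, for any $N$, without excluding any value of the gravity $g>0$ or of the surface tension $\kappa>0$. Resonances of all orders, Wilton ripples included, are allowed, and no parity is assumed. The result holds for data in any Gevrey class, when the depth is infinite, algebraic, or outside a set of Hausdorff dimension zero. For trigonometric polynomial data it holds for every depth as well. We also give a version for Sobolev data, under explicit arithmetic conditions which allow resonances. The proof uses a partial normal form to confine the energy to a finite set of Fourier modes, which we construct by Diophantine arguments.

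# 0. Introduction

## 0.1 Main theorems

Consider an irrotational perfect fluid of depth $h\in\,]0,+\infty]$ with free surface $y=\eta(t,x)$, $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\psi$ be the trace of the velocity potential and $G(\eta)$ the Dirichlet-Neumann operator. Then $u=(\eta,\psi)$ solves

$$
\partial_t\eta=G(\eta)\psi,\qquad 
\partial_t\psi=-g\eta+\kappa\,\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .\tag{0.1}
$$

We take $\eta$ with zero mean and $\psi$ modulo constants. The linear frequencies are
$$\Omega(n)=\sqrt{n(g+\kappa n^2)\tanh(hn)},\qquad n\ge1 .$$
Set $\Lambda=(G(0)/(g+\kappa D^2))^{1/4}$ and $z=(\Lambda^{-1}\eta+i\Lambda\psi)/\sqrt2$, with Fourier coefficients $z_j$, $j\neq0$. We endow $X^s=H_0^{s+1/4}\times\dot H^{s-1/4}$ with the norm $\|u\|_s^2=\sum|j|^{2s}|z_j|^2$. We denote by $\Pi_{\le\mu},\Pi_{>\mu}$ the projectors on $|j|\le\mu$ and $|j|>\mu$.

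Berti and Delort [BD] proved that, for $(g,\kappa)$ outside a set of measure zero, smooth enough even data of size $\epsilon$ give solutions on a time interval of length $c_N\epsilon^{-N}$, for any $N$. Berti, Maspero and Murgante [BMM] removed the parity assumption and allowed constant vorticity, again for almost every $\kappa$. Both works rely on the absence of nontrivial resonances $\sum\pm\Omega(n_i)=0$, with quantitative lower bounds. For arbitrary parameters, the best lifespan known to us is $c\epsilon^{-2}$, due to Berti, Feola and Franzoi [BFF].

Our goal is to reach the time $\epsilon^{-N}$ in the presence of resonances. The height of a polynomial is the largest modulus of its coefficients. The height of an algebraic number is that of its minimal polynomial over $\mathbb Z$.

**Definition 0.1.** For $p\ge1$, the set $\mathcal D_p$ consists of $h=+\infty$ and of the finite depths with the following property. For each $k$ there is $C_k$ such that
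$$|P(e^{-2h})|\ge \exp(-C_kt^p)$$
for all $t\geq1$ and all nonzero $P\in\mathbb Z[Q]$ with at most $k$ monomials, degree $\le t$ and height $\le e^t$.

The complement of $\mathcal D_1$ has Hausdorff dimension zero, and $\mathcal D_4$ contains all algebraic depths (Lemma 6.4). In particular it contains the depth $h=1$ used in the proofs of [BD]. Below, $s_0$ is a fixed large number, independent of $N$.

**Theorem 0.2 (Almost global existence for all $g$ and $\kappa$).** *Let $g>0$ and $\kappa>0$ be arbitrary, and let $h\in\bigcup_p\mathcal D_p$. For any $N\in\mathbb N$, $s\ge s_0$ and $\theta,\vartheta\in\,]0,1[$, there is $\epsilon_0>0$ such that, if $\epsilon<\epsilon_0$ and the datum $u_0$ satisfies*
$$\sum_j e^{2|j|^\theta}|z_j(0)|^2\le\epsilon^2,$$
*then (0.1) has a unique solution $u\in C^0([-\epsilon^{-N},\epsilon^{-N}],X^s)$, and $\|u(t)\|_s\le\epsilon^{1-\vartheta}$ on this interval.*

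For data concentrated on finitely many modes, the depth is arbitrary too.

**Theorem 0.3 (All parameters).** *Let $g>0$, $\kappa>0$ and $h\in\,]0,+\infty]$ be arbitrary. For any $N\in\mathbb N$ and $s\ge s_0$ there is $M$, and for any $d\in\mathbb N$ there are $\epsilon_0,C>0$, such that, if*
$$\epsilon<\epsilon_0,\qquad \|u_0\|_{s+1}\le\epsilon,\qquad\|\Pi_{>d}u_0\|_0\le\epsilon^M,$$
*then (0.1) has a unique solution $u\in C^0([-\epsilon^{-N},\epsilon^{-N}],X^s)$, and $\|u(t)\|_s\le C\epsilon$ on this interval.*

Recall that a real number $a$ is *not a U-number* if for each $k$ there is $C$ such that $|a-\alpha|\ge(2\,\mathrm{height}(\alpha))^{-C}$ for all algebraic $\alpha\ne a$ of degree at most $k$. Algebraic numbers, $e$ and $\pi$ have this property, and the U-numbers form a set of Hausdorff dimension zero [Bu].

**Theorem 0.4 (Sobolev data).** *Let $h\in\mathcal D_1$, and assume that $g/\kappa$ is neither rational nor a U-number. For any $N\in\mathbb N$, $s\geq s_0$ and $\vartheta\in\,]0,1[$, there are $s'$ and $\epsilon_0>0$ such that the conclusion of Theorem 0.2 holds whenever $\|u_0\|_{s'}\le\epsilon<\epsilon_0$.*

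**Remarks.**

- For finite $h\in\mathcal D_1$, Theorem 0.4 covers every exactly resonant value of $g/\kappa$ (see the end of Section 5). These values are all excluded in [BD].
- One would like to treat Sobolev data for all $(g,\kappa,h)$, and we do not achieve this. For rational $g/\kappa$, what our proof lacks is a polynomial bound for integer points on the quadratic twists of an elliptic curve. Such a bound would follow from the $abc$ conjecture.
- For the parameters they allow, [BD] and [BMM] obtain a bound $C\epsilon$ in the norm of the data. Our bounds on the solution are weaker, and we do not treat vorticity.

## 0.2 Introduction to the proof

We do not try to control the exchanges of energy between the excited modes. We look for a finite set $S$ of modes, containing the essential part of the data, from which no resonance can create one or two outside modes. Inside $S$ the Hamiltonian bounds the solution. Outside $S$ we argue in two steps.

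In Section 2 we show that a solution which is small in $X^s$ grows at most linearly in $X^{s+1/8}$. We use the first steps of the reduction of the linearized equations by Alazard-Baldi [AB] and Berti-Montalto [BM]. Deriving polynomial growth from a gain of derivatives goes back to Bourgain [Bo].

In Section 3 we show, by a partial normal form, that the modes far from $S$ remain of size $\epsilon^{M-2}$ in $X^0$, with $M$ as large as we wish. Normal forms of this kind were used in finite dimension by Giorgilli and Muraro [GM]. Interpolation between the two bounds closes the argument.

In Section 4 we construct $S$ by adding resonant modes one after another. If the process lasts too long, we show that $g/\kappa$ is close to an algebraic number $\alpha$, and that many values $n(n^2+\alpha)$ agree up to squares. Splitting resonances into such classes is an idea of Kartashova [Ka]. In Section 6 we bound the size of a class by unit equations, in the manner of Siegel and of Evertse-Silverman [ES].

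# 1. A criterion for long time existence

Write (0.1) as $\partial_tu=F(u)$. This system is Hamiltonian, $\dot z_j=-i\partial H/\partial\bar z_j$, with
$$H=\frac12\int(\psi G(\eta)\psi+g\eta^2)\,dx+\kappa\int\big(\sqrt{1+\eta_x^2}-1\big)dx=\sum_j\Omega(|j|)|z_j|^2+O(z^3).$$
We shall use the following known facts, where $\sigma\geq2$ is a fixed large integer.

**(F1)** For $\tau\ge\sigma$, $F$ extends as a bounded holomorphic map from a ball centered at $0$ in the complexification of $X^\tau$ into that of $X^{\tau-3/2}$. This follows from the analyticity of $G$ ([CN], [La], [BMV]). Moreover $H(u)\asymp\|u\|_{3/4}^2$ for $u$ small in $X^\sigma$.

**(F2)** For each $k$, if $\eta$ is smooth and small in a high enough Sobolev norm, then $G(\eta)-|D|$ is an integral operator with kernel bounded in $C^k$ ([BM, §2.4], [BBHM, Appendix A]).

**(F3)** One has $dG(\eta)[\hat\eta]\psi=-G(\eta)(B\hat\eta)-\partial_x(V\hat\eta)$, where $B=(G(\eta)\psi+\eta_x\psi_x)/(1+\eta_x^2)$ and $V=\psi_x-B\eta_x$ [La].

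**(F4)** For $s$ large, small enough data in $X^s$ generate a unique solution in $C^0([-1,1],X^s)$ [BFF, Theorem 1.2].

We also use the following remark.

**(T)** If a holomorphic map commutes with translations, its Taylor term of degree $k$ sends functions with spectrum in $[-\mu,\mu]$ to functions with spectrum in $[-k\mu,k\mu]$.

**Definition 1.1 (Closed sets).** Let $K\ge2$. A set $S$ of integers in $[1,K]$ is *$(r,K)$-closed* if, for all $0\le k\le r$, all $n_1,\dots,n_k\in S$, all signs and all positive integers $m,m'\notin S$,
$$\Big|\Omega(m)+\sum_{i=1}^k\pm\Omega(n_i)\Big|\ge K^{-1},\qquad \Big|\Omega(m)+\Omega(m')+\sum_{i=1}^k\pm\Omega(n_i)\Big|\ge K^{-1}.\tag{1.1}$$

Nothing is required of the resonances inside $S$, nor of the differences $\Omega(m)-\Omega(m')$.

**Theorem 1.2 (Criterion).** *Let $g,\kappa>0$, $h\in\,]0,+\infty]$, $N\in\mathbb N$ and $s\ge s_0$. There are integers $M,r$ and constants $\delta,\epsilon_0,C>0$ such that the following holds for $\epsilon<\epsilon_0$. Assume that $\{1,\dots,rd\}$ is contained in an $(r,K)$-closed set with $K\le\epsilon^{-\delta}$, and that*
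$$\|u_0\|_{s+1}\le\epsilon,\qquad\|\Pi_{>d}u_0\|_0\le\epsilon^M .$$
*Then (0.1) has a unique solution in $C^0([-\epsilon^{-N},\epsilon^{-N}],X^s)$, and $\|u(t)\|_s\le CK^s\epsilon$.*

# 2. High frequency estimate

**Proposition 2.1 (Linear growth of a higher norm).** *For $s\ge s_0$ there are $\delta_s,C>0$ such that any solution $u\in C^0([0,T],X^s)$ with $\sup_t\|u(t)\|_s\le\delta_s$ and $\|u(0)\|_{s+1}\le1$ satisfies*
$$\sup_t\|u(t)\|_{s+1/8}\le C(1+T).$$

*Proof.* By dyadic summation, it suffices to show that for large $\lambda$
$$\|\Pi_{>\lambda}\Pi_{\le2\lambda}u(t)\|_0\le C(1+T)\lambda^{-s-1/4}.\tag{2.1}$$

**Step 1: Linearization.** Set $\mu=\lambda^{1-1/(4s)}$, $\underline u=(\underline\eta,\underline\psi)=\Pi_{\le\mu}u$ and $v=u-\underline u$. Then
$$\|v(t)\|_0\le\lambda^{-s+1/4},\qquad\|v(0)\|_0\le\mu^{-s-1}\le\lambda^{-s-1/4}.\tag{2.2}$$
Write $\partial_tv=dF(\underline u)v+f$. Since $\partial_tv=\Pi_{>\mu}F(u)$, (F1) gives $\|f\|_0\le C\mu^{\sigma-s}$. We also have
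$$f=F(\underline u)-\Pi_{\le\mu}F(u)+O(\|v\|_\sigma^2)\quad\text{in }X^0.$$
By (T), only the Taylor terms of $F$ of degree larger than $\lambda/(32\mu)$ contribute to $\Pi_{>\lambda/32}F(\underline u)$. By Cauchy's estimates their sum is $O(2^{-\lambda/(32\mu)})$. Hence, if $s_0\ge2\sigma+2$,
$$\|f\|_0\le C\lambda^{\sigma-s+1/4},\qquad\|\Pi_{>\lambda/32}f\|_0\le C\lambda^{-s-1}.\tag{2.3}$$

By the equation, $\underline u$, $\partial_t\underline u$ and $\partial_t^2\underline u$ are $O(\delta_s)$ in $X^{s-3}$. For $s_0$ large, the coefficients introduced below are thus bounded in $C^{\sigma+10}$, uniformly in $t$ and $\lambda$. So are the time derivatives of $W$, $\nu$ and $\beta$.

**Step 2: Reduction to a scalar equation.** Let $B,V$ be computed at $\underline u$. Write $v=(\hat\eta,\hat\psi)$ and introduce the good unknown $\omega=\hat\psi-B\hat\eta$. By (F3), the homogeneous equation $\partial_tv=dF(\underline u)v$ reads
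$$\hat\eta_t+(V\hat\eta)_x=G(\underline\eta)\omega,\qquad \omega_t+V\omega_x=\kappa\big((1+\underline\eta_x^2)^{-3/2}\hat\eta_x\big)_x-(g+B_t+VB_x)\hat\eta .$$

Let $y=Y(t,x)=l(t)^{-1}\int_0^x(1+\underline\eta_x^2)^{1/2}$, where $l(t)$ is chosen so that $Y(t,2\pi)=2\pi$. Define $\zeta,\phi,W,\nu$ by
$$\hat\eta=Y_x\,\zeta\circ Y,\qquad\omega=\phi\circ Y,\qquad W\circ Y=Y_t+VY_x,\qquad\nu=(\kappa l^{-3})^{1/2}.$$
The Hilbert transform commutes with composition by $Y$, up to an operator whose kernel is a constant multiple of
$$\cot\frac{x-x'}2-Y_x(x')\cot\frac{Y(x)-Y(x')}2 ,$$
and this kernel is regular. Together with (F2), this gives
$$\zeta_t+(W\zeta)_y=|D|\phi+\mathcal R_0\phi,\qquad\phi_t+W\phi_y=\nu^2\zeta_{yy}-b\,\zeta,$$
where $b$ is a function and $\mathcal R_0$ has a kernel bounded in $C^2$. No term in $\zeta_y$ appears in the second equation, because $(1+\underline\eta_x^2)^{-3/2}=(lY_x)^{-3}$.

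Set
$$U=\mathcal T(t)v=\nu^{1/2}|D|^{1/4}\zeta+i\nu^{-1/2}|D|^{-1/4}\phi .$$
The map $\mathcal T$ is a uniformly bounded isomorphism from $X^0$ onto the complex $L^2$ functions with zero mean. Modulo operators of order $-1$, and modulo constants,
$$|D|^{1/4}\partial_yW|D|^{-1/4}=W\partial_y+\tfrac54W_y,\qquad |D|^{-1/4}W\partial_y|D|^{1/4}=W\partial_y-\tfrac14W_y .$$
Restoring the source term, we obtain
$$\mathcal LU=\beta\bar U+\mathcal RU+\mathcal Tf,\qquad \mathcal L=\partial_t+i\nu|D|^{3/2}+W\partial_y+\tfrac12W_y,\tag{2.4}$$
where $\beta=\frac{\dot\nu}{2\nu}-\frac34W_y$ and $\mathcal R$ is a real linear operator, uniformly bounded from $L^2$ to $H^{1/2}$.

Up to factors $|j|^{\pm1/4}|n|^{\pm1/4}$, the Fourier matrix elements of $\mathcal T^{\pm1}$ are sums of integrals $\int A(x)e^{\pm i(jx-nY(x))}dx$. Since $Y_x$ is close to $1$, integrations by parts show that
$$\text{these elements are } O\big((|j|+|n|)^{-\sigma-8}\big)\quad\text{if } |n|\ge2|j| \text{ or } |j|\ge2|n| .\tag{2.5}$$
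With (2.3), this yields $\|\Pi_{>\lambda/8}\mathcal Tf\|_{L^2}\le C\lambda^{-s-1}$.

**Step 3: Elimination of the terms of order zero.** Let $\chi(\xi)=\chi_0(|\xi|/\lambda)$, where $\chi_0\in C_0^\infty(]1/8,8[)$ equals $1$ on $[1/4,4]$. Define
$$\tilde U=\chi(D)U+\frac{2W}{3\nu}|D|^{1/2}\chi'(D)U+\frac{i\beta}{2\nu}|D|^{-3/2}\chi(D)\bar U=U_1+U_2+U_3 .$$
Then $\|U_2\|_{L^2}+\|U_3\|_{L^2}\le C\lambda^{-1/2}\|U\|_{L^2}$.

We use (2.4), the identity $\mathcal L\bar U=\overline{\mathcal LU}+2i\nu|D|^{3/2}\bar U$, and the first order expansion $[m(D),A]\simeq-iA_y\,m'(D)$ of commutators. Modulo terms which are $O(\lambda^{-1/2}\|U\|_{L^2}+\lambda^{-s-1})$ in $L^2$, we get
$$\mathcal LU_1=\beta\chi(D)\bar U-W_yD\chi'(D)U,\qquad\mathcal LU_2=W_yD\chi'(D)U,\qquad\mathcal LU_3=-\beta\chi(D)\bar U .$$
These three expressions add up to zero. Since $\mathcal L-\partial_t$ is skew-adjoint, (2.2) gives
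$$\|\tilde U(t)\|_{L^2}\le C(1+T)\lambda^{-s-1/4},$$
and hence the same bound for $\chi(D)U$. Finally, $\Pi_{>\lambda}\Pi_{\le2\lambda}u=\Pi_{>\lambda}\Pi_{\le2\lambda}\mathcal T^{-1}U$. By (2.5), the contribution of $(1-\chi(D))U$ to this expression is $O(\lambda^{-1}\|U\|_{L^2})$. This proves (2.1). ∎

# 3. Normal forms and proof of Theorem 1.2

Let $\mathcal H^\tau$ be the complexification of $X^\tau$, with independent coordinates $z_j^+,z_j^-$, equal to $z_j,\bar z_j$ at real points. Given $S$, we write $Z=Z'+Z''$, where $Z'$ contains the modes with $|j|\in S$. In this section $C$ denotes constants depending only on $r,s,g,\kappa,h$.

## 3.1 A partial normal form

**Lemma 3.1.** *Let $S$ be $(r,K)$-closed. There is a real symplectic change of variables $z=\mathcal F(Z)$, commuting with translations, with the following properties.*

*(i) For $\tau\in\{0,\sigma-\frac32,\sigma,s\}$, the maps $\mathcal F^{\pm1}$ are holomorphic on the ball of radius $K^{-C}$ of $\mathcal H^\tau$, and $\|\mathcal F^{\pm1}(Z)-Z\|_\tau\le K^C\|Z\|_\tau^2$.*

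*(ii) Along any solution of (0.1) in $C^0_tX^s$ which stays in the ball of radius $K^{-C}$ of $X^\sigma$,*
$$\Big|\frac d{dt}\|Z''\|_0^2\Big|\le K^C\big(\|Z\|_\sigma^{r+1}+\|Z''\|_\sigma^3\big).$$

*Proof.* Call a monomial *bad* if it is the product of a monomial in $Z'$ by $Z_m^\pm$, by $Z_m^+Z_{m'}^+$ or by $Z_m^-Z_{m'}^-$, with $|m|,|m'|\notin S$. The other monomials of degree at most two in $Z''$ Poisson commute with $I=\sum_{|j|\notin S}Z_j^+Z_j^-$.

We remove the bad monomials by induction on their degree $k=3,\dots,r$. At step $k$, the Hamiltonian $\tilde H$ is real, is translation invariant, has the same quadratic part $H_2$ as $H$, and has no bad monomial of degree less than $k$. Its vector field $\tilde X$ is holomorphic and bounded by $K^C$ from the ball of radius $K^{-C}$ of $\mathcal H^\sigma$ to $\mathcal H^{\sigma-3/2}$. For $k=3$ this is (F1).

Consider a bad monomial of degree $k$ with two outside modes $m,m'$. Translation invariance gives $\big||m|-|m'|\big|\le rK$. Cauchy's estimate, applied to the component $m'$ of $\tilde X$, bounds its coefficient by
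$$K^C|m|^\sigma|m'|^{3/2-\sigma}\le K^C|m'|^{3/2}.$$
By (1.1), the corresponding divisor has modulus at least
$$\max\big(K^{-1},\,\Omega(|m'|)-r\Omega(K)\big)\ge K^{-C}|m'|^{3/2}.$$
For a bad monomial with one outside mode $m$, we have $|m|\le rK$. Its coefficient is at most $K^C$, and its divisor is at least $K^{-1}$.

The real polynomial $\Gamma$ such that $\{H_2,\Gamma\}$ cancels the bad terms of degree $k$ therefore has coefficients bounded by $K^C$. It involves at most $K^C$ monomials in $Z'$. Each of them is multiplied by a single outside variable, or by sums $\sum_m c_mZ_m^\pm Z_{n-m}^\pm$ with $|n|\le rK$. Thus the vector field of $\Gamma$ is a homogeneous polynomial of degree $k-1\geq2$ from $\mathcal H^\tau$ to itself, of norm at most $K^C$, for the four values of $\tau$.

Its time one flow $\mathcal F_k$ is symplectic and satisfies (i). The vector field of $\tilde H\circ\mathcal F_k$ is $(d\mathcal F_k)^{-1}\tilde X\circ\mathcal F_k$. By (i) for $\tau=\sigma$ and $\tau=\sigma-\frac32$, it satisfies the bound required at step $k+1$. The terms of degree less than $k$ are unchanged. We set $\mathcal F=\mathcal F_3\circ\dots\circ\mathcal F_r$.

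For the final Hamiltonian, $\frac d{dt}I=dI\cdot\tilde X$ is holomorphic and bounded by $K^C$ on a ball of radius $K^{-C}$ of $\mathcal H^\sigma$. Its Taylor terms of degree at most $r$ vanish to third order at $Z''=0$. Cauchy's estimates give (ii). ∎

By (i) and (T), for any $\mu$ and any $Z$ with $\|Z\|_0\le K^{-C}$,
$$\|\Pi_{>r\mu}\mathcal F^{\pm1}(Z)\|_0\le K^C\big(\|\Pi_{>\mu}Z\|_0+\|Z\|_0^{r+1}\big).\tag{3.1}$$
Indeed, $\mathcal F^{\pm1}$ is Lipschitz, and its Taylor polynomial of degree $r$ evaluated at $\Pi_{\le\mu}Z$ has spectrum in $[-r\mu,r\mu]$.

## 3.2 Proof of Theorem 1.2

Take $s_0\ge6\sigma$, an integer $M\ge(8s+1)(N+2)+2$, and $r=4M+2N$. Choose $\delta\le1/(4s)$ so small that all the factors $K^C$ above are at most $\epsilon^{-1/4}$. By reversibility we consider only positive times.

Assume that the solution exists on $[0,T]$, with $T\le\epsilon^{-N}$ and $\|u(t)\|_s\le\epsilon^{1/2}$. Let $Z=\mathcal F^{-1}(z)$ and $y=\|Z''\|_0^2$. Since $S$ contains $\{1,\dots,rd\}$, (3.1) gives $y(0)\le\epsilon^{2M-1}$.

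We have $\|Z\|_s\le2\epsilon^{1/2}\le1$, so by interpolation $\|Z''\|_\sigma\le\|Z''\|_0^{5/6}$. Lemma 3.1 then yields
$$|\dot y|\le\epsilon^{-1}\big(\epsilon^{r/2}+y^{5/4}\big).$$
As long as $y\le\epsilon^{2M-2}$, integration gives $y\le3\epsilon^{2M-1}$, because $r/2=2M+N$ and $M\ge2N+5$. Hence $y\le\epsilon^{2M-2}$ on $[0,T]$. By (3.1) with $\mu=K$,
$$\|\Pi_{>rK}u(t)\|_0\le\epsilon^{M-2}.$$

Proposition 2.1 gives $\|u(t)\|_{s+1/8}\le C\epsilon^{-N}$. Interpolating,
$$\|\Pi_{>rK}u(t)\|_s\le C\epsilon^{(M-2)/(8s+1)-N}\le C\epsilon^2 .$$
On the other hand, conservation of $H$ and (F1) give
$$\|\Pi_{\le rK}u(t)\|_s\le(rK)^s\|u(t)\|_{3/4}\le CK^s\epsilon .$$
Thus $\|u(t)\|_s\le CK^s\epsilon\le C\epsilon^{3/4}$, which improves the bootstrap assumption. By (F4), the solution extends up to time $\epsilon^{-N}$ with this bound. ∎

# 4. Construction of closed sets

Set $a=g/\kappa$ and $q=e^{-2h}$. We normalize $\Omega(n)^2=n(n^2+a)\tanh(hn)$, which only changes $K$ by a constant factor. The classical theorems of Liouville, Gelfond and Northcott used below may be found in [BG].

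## 4.1 Relations and their polynomials

Fix $R=r+2$. A *relation* $\rho$ is a family of $k\ge1$ distinct positive integers $n_i$, called its modes, together with nonzero integers $c_i$ such that $\sum|c_i|\le R$. We write $\Omega(\rho)=\sum c_i\Omega(n_i)$. We shall use a standard fact from Kummer theory.

**(K)** Over a field of characteristic zero, square roots of nonzero elements which are distinct modulo squares are linearly independent. In particular, suppose $\sum\pm c_i\sqrt{f_i}=0$ for nonzero rational functions $f_i$ on a smooth curve. Then there is no point at which exactly one $f_i$ has odd order.

For $D\le+\infty$, set
$$f_n(X,Q)=\begin{cases}n(n^2+X)\dfrac{1-Q^n}{1+Q^n}&\text{if } n\le D\text{ and }h<\infty,\\[1mm] n(n^2+X)&\text{otherwise.}\end{cases}$$
We call the modes of the first kind *shallow*. Define
$$\Phi_\rho^D=\prod_{n_i\text{ shallow}}(1+Q^{n_i})^{2^{k-1}}\ \prod_{\pm}\Big(\pm c_1\sqrt{f_{n_1}}\pm\dots\pm c_k\sqrt{f_{n_k}}\Big)\in\mathbb Z[X,Q].$$
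This polynomial is nonzero, by (K) at $X=-n_1^2$. It has degree at most $2^{R-1}$ in $X$ and at most $CD$ in $Q$. It has at most $C$ monomials and height at most $C(\max n_i)^C$, where $C=C(R)$. Moreover,
$$\text{if }\alpha>0\text{ and }\rho\text{ has a shallow mode, then }\Phi_\rho^D(\alpha,Q)\not\equiv0.\tag{4.1}$$
Indeed, let $n$ be the largest shallow mode. At a primitive $2n$-th root of unity, $f_n(\alpha,\cdot)$ has a simple pole, while the other $f_{n_i}(\alpha,\cdot)$ are finite and nonzero. So (K) applies.

For an algebraic number $\alpha>0$, two positive integers $n,m$ are in the same *$\alpha$-class* if $n(n^2+\alpha)/(m(m^2+\alpha))$ is a square in $\mathbb Q(\alpha)$.

## 4.2 A dichotomy

**Proposition 4.1.** *Let $a>0$, $h\in\mathcal D_p$ and $r\geq 1$. There is $C_*>1$ such that, with $p_*=p^{C_*}$, the following holds. If $\lambda\ge C_*$ is an integer, $L=e^\ell\ge\lambda^{C_*}$ and $C_*\ell^{p_*}\le\lambda$, then one of these statements is true.*

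*(a) The set $\{1,\dots,\lambda\}$ is contained in an $(r,K)$-closed set with $\log K\le C_*\ell^{p_*}$.*

*(b) There are an algebraic number $\alpha>0$, of degree $\le C_*$ and height $\le\lambda^{C_*}$, with $|a-\alpha|\le1/L$, and an integer $n_0\le\lambda$ whose $\alpha$-class meets every interval $]x,C_*x]$, $\lambda\le x\le L$.*

*Proof.* Set $B=2^{R+2}$ and $J=R+3+(B+1)R$. Define levels
$$D_0=\ell,\qquad D_{j+1}=AD_j^p\quad(j<J).$$
The constants $C,C_0,C_1,C_2$ below depend only on $a,h,p,r$. We choose $A$ large with respect to them, and then $C_*$ large. In particular $D_J\le C_*\ell^{p_*}\le\lambda$. A relation is called *resonant* if its modes are at most $L^2$ and $|\Omega(\rho)|\le e^{-D_J}$.

**Step 1: The closure process.** Start from $S_0=\{1,\dots,\lambda\}$. If $S_i\subset[1,L]$ violates (1.1) with $K=e^{D_J}$, add to it the corresponding modes $m$, or $m$ and $m'$, to get $S_{i+1}$. These *new modes* occur with positive coefficients in a resonant relation whose other modes lie in $S_i$. They are therefore at most $C_0\max S_i$.

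If the process stops inside $[1,L]$, then (a) holds. We assume from now on that it produces a mode larger than $L$, and we prove (b). Let $\rho_0$ be the first relation used. Its modes are at most $C_0\lambda$.

**Step 2: Elimination.** Say that $j<J$ is a *gap* of $\rho$ if $\rho$ has no mode in $]D_j,D_{j+1}]$. All indices but at most $R$ are gaps. Call a nonzero $\Phi\in\mathbb Z[X,Q]$ *$j$-small* if

- it has at most $C$ monomials and height at most $L^C$,
- it has degree at most $2^R$ in $X$ and at most $CD_j$ in $Q$,
- $|\Phi(a,q)|\le e^{-D_{j+1}/C}$.

When $h=\infty$, the variable $Q$ does not occur. Since $\tanh(hn)=1+O(q^n)$, the polynomial $\Phi_{\rho,j}:=\Phi_\rho^{D_j}$ is $j$-small whenever $\rho$ is resonant and $j$ is one of its gaps. We claim the following.

$(*)$ *Any family of at most $B+1$ $j$-small polynomials has a common root $X$ in the algebraic closure of $\mathbb Q(Q)$.*

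Let $\Phi_0,\Phi_1,\dots$ be such a family. By Definition 0.1, each $\Phi_i$ has positive degree in $X$ if $A$ is large. Suppose there is no common root. For some integer $0\le b\le2^RB$, the polynomial $\Psi=\sum_{i\ge1}b^{i-1}\Phi_i$ has no root in common with $\Phi_0$, since each root of $\Phi_0$ excludes fewer than $B$ values of $b$.

The resultant of $\Phi_0$ and $\Psi$ in $X$ is then a nonzero element of $\mathbb Z[Q]$. It has a bounded number of monomials, degree $O(D_j)$ and height $L^{O(1)}$. It is a combination of $\Phi_0$ and $\Psi$ with coefficients of size $L^{O(1)}$ at $(a,q)$, so its value at $q$ is at most $L^{O(1)}e^{-AD_j^p/C}$. For $A$ large this contradicts Definition 0.1. For $h=\infty$, it contradicts the fact that the resultant is a nonzero integer. This proves $(*)$.

By Gelfond's inequality, there is $C_1$ such that, for resonant $\rho$, all divisors in $\mathbb Z[X]$ of the $\Phi_{\rho,j}$ have height at most $L^{C_1}$. We distinguish two cases.

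**Step 3: The case where some nonzero $P\in\mathbb Z[X]$, of degree $\le2^R$ and height $\le L^{C_1}$, satisfies $|P(a)|\le e^{-D_{R+2}}$.**

Some root $\alpha$ of $P$ satisfies $|a-\alpha|\le\exp(-2^{-R}D_{R+2})\le1/L$. By Liouville's inequality applied to $\alpha-\bar\alpha$, this root is real, and it is positive. Its minimal polynomial is $j$-small for all $j\le R$.

Any resonant $\rho$ has a gap $j\le R$, and $(*)$ implies $\Phi_{\rho,j}(\alpha,Q)\equiv0$. By (4.1), $\rho$ has no shallow mode. So either $h=\infty$, or all its modes exceed $D_{j+1}$. Hence
$$\Big|\sum c_i\sqrt{n_i(n_i^2+\alpha)}\Big|\le L^Ce^{-D_1/C}.$$
The sum is an algebraic number of bounded degree and height $L^{O(1)}$. By Liouville's inequality it vanishes, if $A$ is large. Also, $\Phi_{\rho_0,j}$ is a polynomial in $X$ alone, of height at most $\lambda^C$, with root $\alpha$. So $\alpha$ has height at most $\lambda^{C_*}$.

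By (K), the part of each resonant relation carried by one $\alpha$-class vanishes separately. New modes have positive coefficients. Therefore each new mode is in the class of an older one, and is at most $C$ times the largest older mode of that class. The class of a mode exceeding $L$ then satisfies (b).

**Step 4: The case where there is no such $P$.** We derive a contradiction.

Let $C_2>1$ be a constant fixed below. For $C_*$ large, the process produces $B$ distinct new modes $m_1,\dots,m_B>\lambda^{C_2}$, belonging to resonant relations $\rho_1,\dots,\rho_B$. By the choice of $J$, the relations $\rho_0,\dots,\rho_B$ have a common gap $j\ge R+2$. No $m_i$ is shallow, since $D_j\le\lambda$.

Write $\Phi_{\rho_0,j}=P(X)\Psi(X,Q)$, where $P$ is the greatest common divisor of the coefficients of the powers of $Q$. By assumption $|P(a)|>e^{-D_{R+2}}$, so $\Psi$ is $j$-small. By $(*)$, the polynomials $\Psi,\Phi_{\rho_1,j},\dots,\Phi_{\rho_B,j}$ have a common root $\alpha$. As $\Psi$ has no constant root, $\alpha$ is a nonconstant algebraic function of $Q$. (For $h=\infty$ this is already absurd.)

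Let $\mathcal C$ be the smooth projective curve with function field $\mathbb C(Q,\alpha)$. Let $d_1$ and $d_2\le2^R$ be the degrees of the functions $\alpha$ and $Q$ on $\mathcal C$.

*We claim that all zeros of $\alpha+m_i^2$ on $\mathcal C$ have even order.* Suppose that one of them has odd order. By (K), $\rho_i$ has another mode $n$ such that $f_n(\alpha,Q)$ has odd order there. At this point $\alpha+n^2$ is finite and nonzero. So $n$ is shallow, and $Q$ takes a value $\xi$ with $\xi^{2n}=1$.

Write $\Phi_{\rho_0,j}=(Q-\xi)^e\tilde\Phi$ with $\tilde\Phi(X,\xi)\not\equiv0$. The multiplicity of a nonzero root of a polynomial is less than its number of monomials, so $e\le C$. The coefficients of
$$\tilde\Phi(X,\xi)=\frac1{e!}\partial_Q^e\Phi_{\rho_0,j}(X,\xi)$$
are algebraic integers whose conjugates are all bounded by $(\lambda D_j)^C\le\lambda^{2C}$. Since $\tilde\Phi(\alpha,Q)=0$ on $\mathcal C$, we have $\tilde\Phi(-m_i^2,\xi)=0$. Apply an embedding for which the leading coefficient has modulus at least $1$. Cauchy's bound on the roots gives $m_i^2\le1+\lambda^{2C}$, which is false if $C_2$ is large. The claim follows.

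Each of the $B$ values $-m_i^2$ thus contributes at least $d_1/2$ to the ramification of $\alpha:\mathcal C\to\mathbb P^1$. By Riemann's inequality, the genus $\mathfrak g$ of $\mathcal C$ is at most $(d_1-1)(d_2-1)$. The Riemann-Hurwitz formula gives
$$Bd_1/2\le2\mathfrak g-2+2d_1<2d_1d_2 .$$
Hence $B<4d_2\le2^{R+2}$, a contradiction. ∎

# 5. Proof of the main theorems

We use Lemmas 6.1 to 6.3, proved in the next section. Let $M,r,\delta$ be given by Theorem 1.2. Replacing $N$ by $N+1$, we may allow a fixed constant in front of $\epsilon$ in its assumption on $\|u_0\|_{s+1}$.

**Proof of Theorem 0.2.** Apply Proposition 4.1 with $\ell=\lambda^{\theta/(3p_*)}$ and $\lambda$ large. In case (b), one class would have at least $c\lambda^{\theta/(3p_*)}$ elements, which contradicts Lemma 6.1. So, for all large $\lambda$,
$$\{1,\dots,\lambda\}\text{ is contained in an }(r,K)\text{-closed set with }\log K\le\lambda^{\theta/2}.\tag{5.1}$$
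Take $d=\lceil(M\log(1/\epsilon))^{1/\theta}\rceil$ and $\lambda=rd$. Then $\|\Pi_{>d}u_0\|_0\le\epsilon^M$ and $\log K=O(\sqrt{\log(1/\epsilon)})$. Theorem 1.2 gives the conclusion. ∎

**Proof of Theorem 0.3.** It suffices to find one closed set containing $\{1,\dots,rd\}$, for then $K$ is independent of $\epsilon$. If $h=\infty$, use (5.1). If $h<\infty$, Lemma 6.3 provides $\lambda\ge rd$ larger than all modes of the relations with $\Omega(\rho)=0$. For $S=\{1,\dots,\lambda\}$, the left hand sides of (1.1) are nonzero, and only finitely many of them are less than $1$. So $S$ is $(r,K)$-closed for some $K$. ∎

**Proof of Theorem 0.4.** Here $p=p_*=1$. Apply Proposition 4.1 with $L=\lambda^{A'}$, where $A'$ is a large constant, and with $\lambda$ large. Since $a$ is not a U-number, case (b) forces $\alpha=a$. Then $a$ is an irrational algebraic number, and Lemma 6.2 excludes (b).

Hence (a) holds with $K\le\lambda^{C_*A'}$. Take $d=\lceil\epsilon^{-M/s'}\rceil$ and $\lambda=rd$, so that $\|\Pi_{>d}u_0\|_0\le\epsilon^M$. For $s'$ large we have $K\le\epsilon^{-\min(\delta,\vartheta/(2s))}$, and Theorem 1.2 applies. ∎

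**Remark.** Let $h\in\mathcal D_1$ be finite, and suppose that $\Omega(\rho)=0$ for some relation. By Definition 0.1, $q$ is transcendental and is not a U-number. Since $\Phi_\rho^\infty(a,q)=0$, (4.1) shows that $a$ is transcendental and algebraically dependent on $q$. Such numbers lie in the same Mahler class [Bu]. So Theorem 0.4 applies, as announced.

# 6. Proof of some auxiliary results

## 6.1 Size of the classes

We use a theorem of Evertse [Ev]. In a number field of degree $D$, let $\mathcal S$ be a finite set of places containing the infinite ones. Then $x+y=1$ has at most $3\cdot7^{D+2|\mathcal S|}$ solutions in $\mathcal S$-units.

**Lemma 6.1.** *Let $\alpha>0$ be algebraic, of degree $\le C_*$ and height $\le\lambda^{C_*}$, and let $n_0\le\lambda$, with $\lambda$ large. The $\alpha$-class of $n_0$ has at most $\exp(C\log\lambda/\log\log\lambda)$ elements, where $C$ depends only on $C_*$.*

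*Proof.* Let $P$ be the minimal polynomial of $\alpha$. Let $\Sigma$ be the set of primes dividing $2n_0P(0)P(-n_0^2)$, the leading coefficient of $P$, or its discriminant. Then $|\Sigma|\le C\log\lambda/\log\log\lambda$, so it suffices to bound the size of the class by $C^{|\Sigma|}$.

Let $n$ be in the class. A prime outside $\Sigma$ is unramified in $\mathbb Q(\alpha)$. At the places above it, $n$ and $n^2+\alpha$ are coprime and their product has even valuation. Hence the squarefree part $e$ of $n$ is a product of primes of $\Sigma$. We fix $e$, among $2^{|\Sigma|}$ choices. Then $n^2+\alpha$ is fixed modulo squares of $\mathbb Q(\alpha)$.

We now define three numbers $\beta_i=\sqrt{X+e_i}$.

*If $\alpha$ is irrational*, take $X=n^2$ and $(e_1,e_2,e_3)=(0,\alpha,\alpha')$, where $\alpha'\ne\alpha$ is a conjugate. The $\beta_i$ lie in a field of bounded degree which is independent of $n$.

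*If $\alpha$ is rational*, take $X=n$ and $(e_1,e_2,e_3)=(0,b,-b)$, where $b=\sqrt{-\alpha}$. Fix one element $n_1$ of the class with squarefree part $e$. The norm of $(n+b)/(n_1+b)$ is a rational square. By Hilbert's Theorem 90, this quotient is a squarefree integer $c$ times a square of $\mathbb Q(b)$. Outside $\Sigma$, the field $\mathbb Q(b)$ is unramified and $n+b$, $n-b$ are coprime. So $n+b$ has even valuation there, and so does $n_1+b$. This leaves at most $2^{|\Sigma|+1}$ choices for $c$. Once $c$ is fixed, the $\beta_i$ again lie in a fixed field of bounded degree.

In both cases, $(\beta_i-\beta_j)(\beta_i+\beta_j)=e_i-e_j$ shows that the $\beta_i-\beta_j$ are units outside $\Sigma$. Hence $x=(\beta_1-\beta_2)/(\beta_1-\beta_3)$ and $1-x$ are such units. By Evertse's theorem there are at most $C^{|\Sigma|}$ possible values of $x$.

Finally, $x$ determines $n$. With $t=\beta_1-\beta_3$, we have
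$$2\beta_1=t+\frac{e_1-e_3}{t}=xt+\frac{e_1-e_2}{xt}.$$
As $x\ne1$, this determines $t^2$, and then $\beta_1^2=X$. ∎

**Lemma 6.2.** *Let $\alpha>0$ be an irrational algebraic number and let $C_*>1$. There are $C',x_0$ such that, for $x\ge x_0$, no $\alpha$-class meets all the intervals $]y,C_*y]$, $x\le y\le C'x$.*

*Proof.* Let $\alpha'\neq\alpha$ be a conjugate, and set
$$\xi_n=2n^2+\alpha+\alpha'+2\sqrt{(n^2+\alpha)(n^2+\alpha')},$$
so that
$$\xi_n+(\alpha-\alpha')^2\xi_n^{-1}=4n^2+2\alpha+2\alpha'.\tag{6.1}$$
When $n$ runs through one class, the $\xi_n$ lie in one field, of degree at most $D=2(\deg\alpha)^2$. By (6.1), there is a fixed integer $b\geq 1$ such that $b\xi_n^{\pm1}$ are algebraic integers. Also, under each embedding, $|\xi_n|$ is of order $n^2$ or of order $n^{-2}$.

Suppose that a class meets all the intervals, with $C'=C_*^{2^D+1}$. By the pigeonhole principle it contains $n<m$ in $[x,C'x]$ for which these orders agree under every embedding. Then $\gamma=\xi_m/\xi_n$ has bounded degree, bounded denominator and bounded conjugates. So $\gamma$ belongs to a finite set depending only on $\alpha$ and $C_*$.

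For $x$ large, (6.1) shows that $\gamma\ne\pm1$. The equations (6.1) for $n$ and $m$ then form an invertible linear system in $(\xi_n,\xi_n^{-1})$, so $\xi_n\in\mathbb Q(\alpha,\alpha',\gamma)$. Thus $(n^2+\alpha)(n^2+\alpha')$ is a square in one of finitely many number fields. This quartic has simple roots, so Siegel's theorem on integer points of hyperelliptic curves leaves only finitely many $n$. This is a contradiction for $x$ large. ∎

## 6.2 Exact resonances in finite depth

**Lemma 6.3.** *For any $a>0$, $h<\infty$ and $R$, only finitely many relations satisfy $\Omega(\rho)=0$.*

*Proof.* We first reduce to algebraic $a$ and $q$. The ideal of polynomials in $\mathbb Q[X,Q]$ vanishing at $(a,q)$ is finitely generated. By Tarski's transfer principle it has a real algebraic zero $(a^*,q^*)$ with $a^*>0$ and $0<q^*<1$. If $\Omega(\rho)=0$, then $\Phi_\rho^\infty$ belongs to this ideal. So $\rho$ vanishes at $(a^*,q^*)$, after changing the signs of some $c_i$. We may therefore assume that $a$ and $q$ are algebraic.

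Suppose there is an infinite sequence of vanishing relations. We may fix $k$ and the $c_i$, and assume that $\ell=\log\max n_i\to\infty$. After extraction, each mode is either *low*, $n_i=O(\ell)$, or *high*, $n_i/\ell\to\infty$. The largest mode is high. Let $m$ be the smallest high mode, and let $J$ be the $2k$-th prime.

The series
$$\sqrt{(1-x)/(1+x)}=(1-x)(1-x^2)^{-1/2}=\sum_j\tau_jx^j$$
has nonzero rational coefficients, bounded by $1$. With $b_i=c_i\sqrt{n_i(n_i^2+a)}$, the relation gives
$$\sum_{\text{low}}c_i\Omega(n_i)+\sum_{\text{high}}\sum_{j=0}^J\tau_jb_iq^{jn_i}=O\big(e^{C\ell}q^{(J+1)m}\big).$$

Give the exponent $0$ to the low terms, and the exponent $jn_i$ to the others. After a further extraction, two exponents differ either by $O(\ell)$ or by much more than $\ell$. This groups the terms into clusters.

The sum of a cluster with least exponent $E$ is $q^E$ times an algebraic number of bounded degree and height $e^{O(\ell)}$. By Liouville's inequality it is either zero or of modulus $q^Ee^{O(\ell)}$. Far enough in the sequence, all clusters with $E\le Jm$ therefore have sum zero. Otherwise the first nonzero one would dominate all the other terms and the remainder.

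Let $\mathcal I$ be the set of $i$ with $n_i=m+O(\ell)$, and let $j\le J$ be prime. The cluster of $jm$ contains the terms $(j,i)$ with $i\in\mathcal I$. Any other term $(j',i)$ in it has $1\le j'<j$ and $n_i/m\to j/j'$. For a given $i$, this happens for at most one prime $j$. So, for at least $k$ values of $j$,
$$\sum_{i\in\mathcal I}b_i(q^{n_i})^j=0 .$$
This is impossible, since a nontrivial real exponential sum with at most $k$ terms has at most $k-1$ real zeros. ∎

## 6.3 The condition on the depth

**Lemma 6.4.** *The set $\mathcal D_4$ contains all algebraic $h>0$. The complement of $\mathcal D_1$ has Hausdorff dimension zero.*

*Proof.* For algebraic $\beta\ne0$, Cijsouw's transcendence measure [Ci] implies
$$|P(e^\beta)|\ge\exp\big(-C_\beta(1+\deg P+\log\mathrm{height}(P))^4\big)$$
for all nonzero $P\in\mathbb Z[Q]$. This gives the first statement.

For the second, fix $k$ and a compact interval of depths. For an integer $t\geq1$, there are at most $e^{Ct}$ polynomials $P$ as in Definition 0.1. Let $f(h)=P(e^{-2h})$. Inverting a Vandermonde system gives
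$$\max_{j<k}|f^{(j)}(h)|\ge e^{-Ct}.$$
By Rolle's theorem, each nonconstant $f^{(j)}$ takes any value at most $k$ times. The interval thus splits into a bounded number of pieces, on each of which one $|f^{(j)}|$ is at least $e^{-Ct}$. By the mean value theorem for divided differences, for $A>C$ the set $\{|f|\le e^{-At}\}$ is covered by a bounded number of intervals of length $Ce^{-(A-C)t/k}$.

The depths which lie in such a set for infinitely many $t$ therefore form a set of dimension at most $kC/(A-C)$. A depth outside $\mathcal D_1$ belongs to this set for some $k$ and every $A$. Letting $A\to\infty$ concludes the proof. ∎

# Bibliography

[AB] T. Alazard, P. Baldi, *Gravity capillary standing water waves*, Arch. Ration. Mech. Anal. 217 (2015).

[BBHM] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).

[BD] M. Berti, J.-M. Delort, *Almost global solutions of capillary-gravity water waves equations on the circle*, Lecture Notes UMI 24, Springer, 2018.

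[BFF] M. Berti, R. Feola, L. Franzoi, *Quadratic life span of periodic gravity-capillary water waves*, Water Waves 3 (2021); arXiv:1905.05424.

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine geometry*, Cambridge Univ. Press, 2006.

[BM] M. Berti, R. Montalto, *Quasi-periodic standing wave solutions of gravity-capillary water waves*, Mem. Amer. Math. Soc. 263 (2020); arXiv:1602.02411.

[BMM] M. Berti, A. Maspero, F. Murgante, *Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence*, Ann. PDE 10 (2024); arXiv:2212.12255.

[BMV] M. Berti, A. Maspero, P. Ventura, *On the analyticity of the Dirichlet-Neumann operator and Stokes waves*, arXiv:2201.04675.

[Bo] J. Bourgain, *On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE*, Int. Math. Res. Not. (1996).

[Bu] Y. Bugeaud, *Approximation by algebraic numbers*, Cambridge Univ. Press, 2004.

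[Ci] P. L. Cijsouw, *Transcendence measures of exponentials and logarithms of algebraic numbers*, Compositio Math. 28 (1974).

[CN] W. Craig, D. Nicholls, *Traveling two and three dimensional capillary gravity water waves*, SIAM J. Math. Anal. 32 (2000).

[ES] J.-H. Evertse, J. Silverman, *Uniform bounds for the number of solutions to $Y^n=f(X)$*, Math. Proc. Cambridge Philos. Soc. 100 (1986).

[Ev] J.-H. Evertse, *On equations in $S$-units and the Thue-Mahler equation*, Invent. Math. 75 (1984).

[GM] A. Giorgilli, D. Muraro, *Exponentially stable manifolds in the neighbourhood of elliptic equilibria*, Boll. Unione Mat. Ital. B 9 (2006).

[Ka] E. Kartashova, *Nonlinear resonances of water waves*, arXiv:0905.0050.

[La] D. Lannes, *The water waves problem*, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.
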